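\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\DeclareMathOperator{\Asc}{Asc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spn}{span}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\e}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{On the singular locus of a Schubert variety in type $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

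\begin{abstract}
For $w$ in the Weyl group of type $D_n$, we determine the irreducible components of the singular locus of the Schubert variety $X_w$. They are indexed by five explicit families of configurations in signed permutations, giving the type $D$ counterpart of a theorem of Billey--Warrington, Cortez, Kassel--Lascoux--Reutenauer, and Manivel from 2001.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a complex semisimple group, $T\subset B$ a maximal torus and a Borel subgroup, and $W$ the Weyl group. The singular locus of a \emph{Schubert variety} $X_w=\overline{BwB/B}$ is closed and $B$-stable, so its irreducible components are Schubert varieties $X_y$. Listing these $y$ determines every singular point of $X_w$.

For $G=\SL_n$ the list was found in four independent works, which proved a conjecture of Lakshmibai and Sandhya \cite{LS}. It is conveniently stated using \emph{interval patterns} \cite{WY08,Woo10}. An interval $[y,w]$ is an \emph{occurrence} of $[u,v]$ if $y$ and $w$ lie in one coset of a conjugate of a parabolic subgroup, flatten there to $u$ and $v$, and satisfy $\ell(w)-\ell(y)=\ell(v)-\ell(u)$.

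\begin{theorem}[\cite{BW,Cortez,KLR,Manivel}]
\label{thm:type-A}
Let $G=\SL_n$. Then $X_y$ is a component of the singular locus of $X_w$ if and only if $[y,w]$ is an occurrence of an interval from one of three explicit families, whose smallest members are $[2143,4231]$, $[1324,3412]$, and $[14325,45312]$.
\end{theorem}

In other types, the smooth Schubert varieties are characterized by pattern avoidance \cite{Billey,BP}. Singular points can be detected using tangent spaces \cite[Ch.~5]{BL}, the nil Hecke ring \cite{Kumar}, or Peterson translates \cite{CK03,CK06}. These tests do not say which $y$ index the components. That is known for minuscule and cominuscule Schubert varieties \cite{BrionPolo,Robles}, but for full flag varieties Woo observed in 2009 that there was not even a conjecture \cite{Woo09}; see \cite[\S8]{WY23} for a survey. Recent examples of Dou \cite{Dou} show that the singular locus in type $D$ can behave differently from that in type $A$.

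\begin{problem}
\label{prob:main}
Describe combinatorially the components of the singular locus of $X_w$ outside type $A$.
\end{problem}

We solve Problem~\ref{prob:main} in type $D$, the other infinite simply-laced family. The answer is phrased in terms of \emph{frames} (Definition~\ref{def:frame}). A frame $F$ for $y$ is a set of roots labeling Bruhat covers of $y$, arranged in one of five shapes. It comes with an explicit signed permutation $\sigma_F$, an integer $d_F$, and an affine cone $C_F$.

\begin{theorem}
\label{thm:main}
Let $G=\SO_{2n}$ and $y,w\in W$. Then $X_y$ is an irreducible component of the singular locus of $X_w$ if and only if $y$ has a frame $F$ such that
\[
w=\sigma_F\,y\qquad\text{and}\qquad \ell(w)=\ell(y)+d_F .
\]
In this case the slice to $X_y$ in $X_w$ is $C_F$.
\end{theorem}

Frames of Shapes II--V give the occurrences of the intervals in Figure~\ref{fig:intervals}. Shape I contains the first two families of Theorem~\ref{thm:type-A}, and also many intervals with no analogue in type $A$ (see Example~\ref{ex:D4}).

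\begin{figure}[h]
\centering\small
\begin{tabular}{|c|l|l|}
\hline
II & $u=[\pm1,\bar2,\dots,\bar m,\ r,\dots,m{+}1]$ & $2\le m<r$\\
 & $v=[\mp1,\bar2,\dots,\overline{m{-}1},\ \bar r,\ r{-}1,\dots,m{+}1,\ \bar m]$ & \\ \hline
III & $u=[r,\dots,1]$, \ $v=[r{-}2,\dots,1,\overline{r{-}1},\bar r]$ & $r\ge4$\\ \hline
IV & $u=[1,r{-}1,\dots,2,r]$, \ $v=[r{-}1,r,r{-}2,\dots,3,1,2]$ & $r\ge5$\\ \hline
V & $u=[4,3,2,1,5]$, \ $v=[5,2,\bar3,\bar4,1]$ & $r=5$\\ \hline
\end{tabular}
\caption{The intervals $[u,\sigma_Fu]$ for Shapes II--V, up to diagram automorphism. The interval for Shape IV is in type $A_{r-1}$, and the others are in type $D_r$.}
\label{fig:intervals}
\end{figure}

Our starting point is an idea of Gaetz and Gao \cite{GG}. To bound the smallest positive power of $q$ in the Kazhdan--Lusztig polynomial $P_{e,w}$, they read a singular pattern in $w$ as a relation $\tau_1+\tau_2=\tau_3+\tau_4$ among inversions, and split it into a relation among the labels of the covers below $w$. We apply this idea at the bottom of $[y,w]$. When $X_y$ is a component, the four-term relations hold among the cover labels themselves, and they overlap enough to determine both the configuration of labels and the element $w$.

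We also use the $T$-curves at a maximal singular point, as do Carrell and Kuttler \cite{CK03,CK06}, and the geometric form of the pattern map due to Billey and Braden \cite{BB}. The construction of slices by sweeping with a Levi subgroup goes back to Brion and Polo \cite{BrionPolo}.

\section{Preliminaries}

\subsection{Conventions for type $D$}
From now on $G=\SO_{2n}$. Write $\bar a=-a$ and $e_{\bar a}=-e_a$. The root system $\Phi$ consists of the vectors $e_b-e_a$ with $a,b\in\pm[n]$ and $a\ne\pm b$, and such a root is positive if $a<b$. The group $W=\D_n$ consists of the signed permutations with an even number of sign changes, written $[w(1),\dots,w(n)]$. The reflection $r_{e_b-e_a}$ exchanges $a$ with $b$ and $\bar a$ with $\bar b$. Set
\[
\Asc(y)\coloneqq\Phi^+\cap y\Phi^+=\{\beta\in\Phi^+\mid r_\beta y>y\}.
\]
Thus $e_b-e_a\in\Asc(y)$ when $a<b$ and $a$ is to the left of $b$ in the word $y(\bar n)\cdots y(n)$. A root which is a sum of elements of $\Asc(y)$ lies in $\Asc(y)$. We call $\beta \in \Asc(y)$ a \emph{label above $y$} if $r_\beta y$ covers $y$.

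\begin{lemma}[Gaetz and Gao {\cite[Lemma~3.2]{GG}}]
\label{lem:split}
A root in $\Asc(y)$ is a label above $y$ if and only if it is not a sum of two roots in $\Asc(y)$.
\end{lemma}

The cited lemma, applied to $w_0y^{-1}$, gives the ``if'' direction. The other direction follows from the chain $y<r_\gamma y<r_\delta r_\gamma y<r_{\gamma+\delta}y$. We often use the consequence that \emph{a difference of two labels is never in $\pm\Asc(y)$}.

\subsection{Slices}
Fix $y$. For $K\subset\Asc(y)$ put $\n_K=\bigoplus_{\beta\in K}\mathfrak g_{-\beta}$, and let $\n=\n_{\Asc(y)}$. We identify $\n$ with the opposite cell $B^-yB/B$ by $\bx\mapsto\exp(\bx)yB$. The coordinate along the \emph{axis} $\n_\beta$ is $x_\beta$, a function of weight $\beta$.

For $y\le w$, the \emph{slice} $N=N_{y,w}\coloneqq X_w\cap\n$ is irreducible and normal, of dimension $\ell(w)-\ell(y)$, and a dense subset of it lies in $BwB/B$. Let $U_y\subset B$ be the unipotent group with roots $\Phi^+\setminus\Asc(y)$. Then $U_y\times\n$ is an open subset of $G/B$ which meets $X_w$ in $U_y\times N$ \cite[Lemma~A.4]{KL}. Hence $X_y$ is a component of the singular locus if and only if the singular locus of $N$ is $\{0\}$. We call such a slice \emph{isolated}.

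The $T$-stable curves in $N$ are the axes $\n_\beta$ for $\beta$ in
\[
E=E(N)\coloneqq\{\beta\in\Asc(y)\mid r_\beta y\le w\}.
\]
Every closed $T$-stable subset of $\n$ of positive dimension contains an axis. By the graded Nakayama lemma, $\C[N]$ is therefore finite over the subalgebra generated by the $x_\beta$ with $\beta\in E$. Comparing weights in an integral equation, we get:
\begin{equation}
\label{eq:cone}
\text{if $x_\zeta\neq0$ on $N$, then $\zeta$ is a nonnegative linear combination of $E$.}
\end{equation}

For $\zeta\in\Asc(y)$, a root vector in $\mathfrak g_\zeta$ defines a vector field on $U_y\times\n$. Restricting it to $\{1\}\times\n$ and projecting to $\n$ gives a derivation $D_\zeta$ of $\C[\n]$ which raises weights by $\zeta$. Its linear part is the action of $\mathfrak g_\zeta$ on the normal space to $X_y$ at $yB$. So $D_\zeta x_\xi$ has a nonzero linear term exactly when $\zeta+\xi$ is a root.

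\begin{lemma}
\label{lem:fields}
A closed irreducible $T$-stable subvariety $N\subset\n$ is a slice if and only if every $D_\zeta$ preserves its ideal.
\end{lemma}
\begin{proof}
The Lie algebra of $B$ is spanned by those of $U_y$ and $T$ together with the $\mathfrak g_\zeta$ for $\zeta\in\Asc(y)$. The condition therefore says that the closure of $U_y\times N$ is $B$-stable.
\end{proof}

\subsection{Patterns}
\label{sec:patterns}
Let $V$ be a subspace spanned by roots, let $\Phi_V=\Phi\cap V$, and let $G_V\supset T$ be the Levi subgroup with roots $\Phi_V$. The orbit $G_V\,yB$ is a copy of the flag variety of $G_V$, in which $yB$ corresponds to the \emph{pattern} $y'$ defined by $\Asc(y')=\Asc(y)\cap V$ \cite{BB}. The opposite cell of $y'$ is $\n_V\coloneqq\n_{\Asc(y)\cap V}$. For $\zeta\in V$, the derivation $D_\zeta$ restricts to the corresponding derivation for $G_V$.

Since $X_w\cap G_V\,yB$ is closed and $(B\cap G_V)$-stable, the irreducible components of $N_V\coloneqq N\cap\n_V$ are slices for $G_V$. Moreover $N_V$ is the fixed locus in $N$ of a subtorus of $T$. So if $N$ is smooth at $p\in N_V$, then so is $N_V$, and $T_pN_V=T_pN\cap\n_V$.

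We need the following standard facts in small rank, where $ij$ stands for $e_j-e_i$.

\begin{lemma}
\label{lem:rank3}
If $\dim V\le3$, the only isolated slices for $G_V$ are two quadric cones in type $A_3$:
\begin{itemize}
\item[(a)] $N_{2143,4231}$, the singular matrices in the space $\n_{\{13,14,23,24\}}$ of $2\times2$ matrices;
\item[(b)] $N_{1324,3412}=\{\bx+\bx'\mid \bx\in\n_{\{12,13\}},\ \bx'\in\n_{\{24,34\}},\ [\bx,\bx']=0\}$.
\end{itemize}
At $y=2143$, the plane $\n_{\{23,14\}}$ is a slice, and the only slices containing both $\n_{13}$ and $\n_{24}$ are the cone \textup{(a)} and $\n$.
\end{lemma}
\begin{proof}
In rank at most three, the only singular simply-laced Schubert varieties are $X_{4231}$ and $X_{3412}$, with singular loci $X_{2143}$ and $X_{1324}$. The equations follow from their rank conditions. The plane is $N_{2143,3412}$. Finally, the only permutations above both $2341$ and $4123$ are $4231$ and $4321$.
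\end{proof}

\subsection{Frames}
Below, $A$ and $M$ are subsets of $\pm[n]$, and $a,b\in\pm[n]$. The elements of $A$, the elements of $M$, and $a,b$ have pairwise distinct absolute values. The letters $i\ne j$ range over $A$, and $k$ ranges over $M$. We write $Q^m$ for the smooth quadric of dimension $m$. The five \emph{shapes} are the following sets of roots.

\begin{center}\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Shape & $E$ & Sizes & $d_F$ & Base of $C_F$\\ \hline
I & $\{e_i+\nu\mid\nu\in\Xi\}$ & $|A|,|\Xi|\ge2$ & $|A|+|\Xi|-1$ & $\PP^{|A|-1}\times\PP^{|\Xi|-1}$\\
II & $\{e_i\pm e_k\}$ & $|A|\ge1,\ |M|\ge2$ & $|A|+2|M|-2$ & $\PP^{|A|-1}\times Q^{2|M|-2}$\\
III & $\{e_i+e_j\}$ & $|A|\ge4$ & $2|A|-3$ & $\Gr(2,|A|)$\\
IV & $\{e_a-e_i\}\cup\{e_i-e_b\}$ & $|A|\ge3$ & $2|A|-1$ & $Q^{2|A|-2}$\\
V & $\{e_a-e_i\}\cup\{e_i+e_j\}$ & $|A|=4$ & $7$ & $\Gr(2,5)$\\ \hline
\end{tabular}
\end{center}

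In Shape I, $\Xi$ is any set of vectors for which all the $e_i+\nu$ are roots. Fixing $i$ gives a \emph{row}, and fixing $\nu$ gives a \emph{column}. There are three kinds of column:
\begin{itemize}
\item $\{e_i-e_k\}_{i}$, for $k$ in some set $S\subset\pm[n]\setminus\pm A$;
\item $\{e_k-e_i\}_{i}$, for $k$ in some set $S'\subset\pm[n]\setminus\pm A$, only when $|A|=2$;
\item $\{-e_i-e_j\}_{i,j}$, only when $|A|=3$.
\end{itemize}

Let $\Psi=\{e_i-e_j\mid i\neq j\in A\}$, together in Shape II with the roots $\pm e_k\pm e_l$ for $k\ne l\in M$. Its Weyl group $W_\Psi$ preserves $E$, and each root of $\Psi$ is a difference of two elements of $E$.

Each shape carries a graph. In Shape I, two roots are adjacent if they share a row or a column. In the other shapes, they are adjacent if they differ by a root of $\Psi$, or if they are orthogonal and lie in different $W_\Psi$-orbits.

\begin{defin}
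\label{def:frame}
A \emph{frame} $F$ for $y$ is a set $E$ of labels above $y$, presented in one of the five shapes. In Shape I we also require:
\begin{itemize}
\item[(C)] if $\beta,\gamma$ lie in one row, $\beta+\gamma=\zeta+\xi$ with $\zeta,\xi\in\Asc(y)$, and $\beta-\zeta,\ \gamma-\zeta\in\Phi^+$, then $\zeta,\xi\in E$.
\end{itemize}
Let $K=\{\gamma_1,\dots,\gamma_p\}$ consist of the lowest root in each $W_\Psi$-orbit of $E$, listed by weakly increasing height. Writing $w_0(\cdot)$ for the longest element of a Weyl group, define
\[
\sigma_F\coloneqq c\,r_{\gamma_1}\cdots r_{\gamma_p},\qquad c\coloneqq w_0(\Psi)\,w_0(\Psi\cap K^\perp).
\]
Let $L$ be the group generated by $T$ and the root subgroups for $\Psi$, and set $C_F\coloneqq L\cdot\n_K\subset\n_E$.
\end{defin}

The variety $C_F$ has dimension $d_F$ and is the cone over the variety in the table. In Shape I it consists of the tensors of rank at most one. In Shapes II and III it is the closure of a highest weight orbit. In Shape IV it consists of the pairs of a vector and a covector which pair to zero. In Shape V it is
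\[
\{(\omega,u)\in\Lambda^2\C^4\oplus\C^4\mid\omega\wedge\omega=0,\ \omega\wedge u=0\}.
\]
In every case the singular locus of $C_F$ is $\{0\}$, and $\beta,\gamma$ are adjacent exactly when $\n_{\{\beta,\gamma\}}\subset C_F$.

In the situation of (C), the roots $\beta-\zeta=\xi-\gamma$ and $\gamma-\zeta=\xi-\beta$ are not in $\pm\Asc(y)$, by Lemma~\ref{lem:split}. So the four roots span a system of type $A_3$ in which $y$ has pattern $2143$, with $\{\beta,\gamma\}=\{13,24\}$, $\zeta=23$, and $\xi=14$. In particular, (C) is unchanged if $\Phi^+$ is replaced by $y\Phi^+$: this only exchanges $\zeta$ and $\xi$.

A \emph{level function} for $E$ is a linear functional $\lambda$ equal to $1$ on $E$.

\begin{lemma}
\label{lem:level}
A set $E$ of labels above $y$ in one of the five shapes has a level function. In Shape I, at most one of the following holds:
\begin{itemize}
\item[(a)] $S\cap\bar S\ne\emptyset$;
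\item[(b)] $S'\cap\bar S'\ne\emptyset$;
\item[(c)] $S\cap\bar S'\ne\emptyset$;
\item[(d)] the column $\{-e_i-e_j\}$ occurs.
\end{itemize}
Moreover, two roots in one row have nonnegative inner product.
\end{lemma}
\begin{proof}
Level functions for Shapes II--V are evident. In Shape I we have $S\cap S'=\emptyset$ because $E\subset\Phi^+$, and this gives the last assertion. Case (a) forces $e_i+e_j\in\Asc(y)$. Cases (b) and (d) force $-e_i-e_j\in\Asc(y)$, and they require different values of $|A|$. Case (c) makes $e_i+e_j$ a difference of labels. So the cases exclude one another.

Let $\lambda(e_k)$ equal $t$, $t-1$, and $t+1$ for $k$ in $A$, $S$, and $S'$ respectively. This is a level function if $t=1,-1,0,-\frac12$ in cases (a)--(d) respectively, and for any $t$ if none of them holds.
\end{proof}

\section{From components to frames}
\label{sec:necessity}

\subsection{Proof strategy}
Throughout this section, $N$ is an isolated slice of dimension $d$, for $G$ or for one of the groups $G_V$, and $E=E(N)$. We define a graph on $E$ in which every induced path on three vertices completes to a four-term relation. Root combinatorics then leaves only the five shapes and one further family. We lift the relations to quadratic equations on $N$. These exclude the further family and show that the graph determines $N$. In Section~\ref{sec:sufficiency} we construct a slice from each frame.

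\subsection{Relations among Bruhat covers}
Define a graph $\Gamma$ on $E$ by declaring $\beta\sim\gamma$ if the axes $\n_\beta$ and $\n_\gamma$ lie in one irreducible component of $N_{\spn(\beta,\gamma)}$. Write $\Gamma(\beta)$ for the set of neighbors of $\beta$, and $\Gamma[\beta]=\Gamma(\beta)\cup\{\beta\}$.

\begin{lemma}
\label{lem:components}
Let $\dim V\le3$, and let $Y$ be an irreducible component of $N_V$. No edge joins $E(Y)$ to the rest of $E\cap V$. If $Y$ is smooth, then $E(Y)$ is a clique of size $\dim Y$. Otherwise $Y$ is one of the cones in Lemma~\ref{lem:rank3}, and $E(Y)$ is an induced $4$-cycle.
\end{lemma}
\begin{proof}
Since $N_V\setminus\{0\}$ is smooth, its components are disjoint and smooth. This gives the first claim, and shows that $Y$ is smooth or isolated. If $Y$ is smooth, the coordinate projection $Y\to T_0Y$ is a $T$-equivariant isomorphism, so each $Y\cap\n_{\spn(\beta,\gamma)}$ is irreducible. The last claim is read off from the equations in Lemma~\ref{lem:rank3}.
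\end{proof}

\begin{prop}
\label{prop:graph}
The graph $\Gamma$ has the following properties.
\begin{itemize}
\item[(i)] Let $\gamma,\delta$ be distinct nonadjacent neighbors of $\beta$. Then $\e=\gamma+\delta-\beta$ is in $E$, and $\beta,\gamma,\e,\delta$ is an induced $4$-cycle, called a \emph{square}, whose quadric cone lies in $N$. Moreover $\gamma-\beta\perp\delta-\beta$.
\item[(ii)] $\Gamma$ is connected, $(d-1)$-regular, and not complete.
\item[(iii)] If $\gamma,\delta$ are at distance two, then two distinct common neighbors are nonadjacent if and only if their sum is $\gamma+\delta$.
\item[(iv)] Every edge is a side of a square.
\item[(v)] Every $\beta\in E$ is a label above $y$, and $T_pN=\n_{\Gamma[\beta]}$ for $0\ne p\in\n_\beta$.
\item[(vi)] The implication in \textup{(C)} holds for any adjacent $\beta,\gamma$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Apply Lemma~\ref{lem:components} to $\spn(\beta,\gamma,\delta)$. Orthogonality holds because a parallelogram inscribed in a sphere is a rectangle.

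(ii) Let $0\neq p\in\n_\beta$. Decomposing under the connected stabilizer of $p$ in $T$, we obtain
\begin{equation}
\label{eq:tangent}
T_pN/\n_\beta=\bigoplus_{V}T_pN_V/\n_\beta,
\end{equation}
where $V$ runs over the planes spanned by $\beta$ and another root. By Lemma~\ref{lem:components}, the summand for $V$ has dimension $|\Gamma(\beta)\cap V|$. So $\Gamma$ is $(d-1)$-regular.

Suppose $\Gamma$ is complete. Then $|E(N_{z,w})|=\ell(w)-\ell(z)$ for $z=y$, and the same holds for $y<z\le w$ by smoothness. By the Carrell--Peterson criterion \cite{Carrell}, these equalities make $X_w$ rationally smooth at $yB$. In simply-laced type a rationally smooth point is smooth, by Peterson's theorem \cite{CK03}. This is a contradiction.

For connectedness, grade $\C[N]$ by height and consider the irreducible projective variety $\operatorname{Proj}\C[N]$. Its $T$-fixed points are the axes in $N$. Any two lie on a connected curve, hence on a connected $T$-stable curve, by Borel's fixed point theorem applied in the Chow variety. Each component of this curve comes from an irreducible surface in $N$ with a dense $T$-orbit. That surface lies in $N_V$ for a plane $V$, so its axes are pairwise adjacent.

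(iii) One direction is contained in (i). Let $\beta,\beta'$ be nonadjacent common neighbors. By (i), they lie on the sphere with diameter $\gamma\delta$, while $\gamma,\delta$ lie on the sphere with diameter $\beta\beta'$. The two diameters thus have equal length, so $\beta$ and $\beta'$ are antipodal on the first sphere.

(iv) If the edge $\beta\beta'$ lies in no square, then $\Gamma[\beta]=\Gamma[\beta']$ by (i). By (ii), some $\e$ is at distance two from $\beta$, giving a square $\beta,\gamma,\e,\delta$. Then $\beta'$ and $\e$ are nonadjacent common neighbors of $\gamma$ and $\delta$. Now (iii) gives $\beta'=\beta$, a contradiction.

(v) By (iv), if $\beta\sim\gamma$ then the component of $N_{\spn(\beta,\gamma)}$ containing $\n_\beta$ is the plane $\n_{\{\beta,\gamma\}}$. With \eqref{eq:tangent}, this computes $T_pN$. Suppose $\beta=\gamma+\delta$ with $\gamma,\delta\in\Asc(y)$. In $V=\spn(\gamma,\delta)$ the element $r_\beta y\le w$ has the longest pattern, so $N_V=\n_V$ is three-dimensional, a contradiction. Now apply Lemma~\ref{lem:split}.

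(vi) In $V=\spn(\beta,\gamma,\zeta)$, the component of $N_V$ containing $\n_\beta$ contains both $\n_{13}$ and $\n_{24}$. It is not the quadric cone, since $\beta\sim\gamma$. By Lemma~\ref{lem:rank3} it is $\n_V$.
\end{proof}

Two positive roots are at squared distance at most $6$. By (i) and (iv), every edge is therefore either \emph{short}, with squared length $2$ and $\ip\beta\gamma=1$, or \emph{long}, with squared length $4$ and $\ip\beta\gamma=0$. Two perpendicular sides of a square are never both long. A triangle with such edges is not obtuse, so together with (i) we get
\begin{equation}
\label{eq:acute}
\ip{\delta-\beta}{\delta'-\beta}\ge0\qquad\text{for all }\delta,\delta'\in\Gamma(\beta).
\end{equation}
By (i) and (iii), a pair $\gamma,\delta$ at distance two and its common neighbors form a \emph{cross-polytope}: a union of \emph{antipodal} pairs with sum $\gamma+\delta$, in which two vertices are adjacent unless they are antipodal. Each of its antipodal pairs determines the same cross-polytope. Similar local conditions appear in Maurer's study of matroid basis graphs \cite{Maurer}.

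\begin{lemma}
\label{lem:long}
If $\beta\beta'$ is a long edge, then $\Lambda=\Gamma(\beta)\setminus\Gamma[\beta']$ is nonempty, and $\Lambda\cup\{\beta\}$ is a clique with only short edges.
\end{lemma}
\begin{proof}
The set $\Lambda$ is nonempty by (iv). For $\beta+\eta\in\Lambda$, part (i) shows that $\eta$ is a root, that $\beta'+\eta\in E$, and that $\ip\eta\beta=\ip\eta{\beta'}=-1$. For two such vectors, positivity of the roots gives
\[
-1\le\ip{\beta+\eta_1}{\beta'+\eta_2}=\ip{\eta_1}{\eta_2}-2 .
\]
So $\ip{\eta_1}{\eta_2}=1$, and $\beta+\eta_1\sim\beta+\eta_2$ by (i).
\end{proof}

\subsection{The possible graphs}
We say that $\Gamma$ has \emph{Shape IV$'$} if it is a cross-polytope $\{e_a-e_k,\ e_k-e_b\mid k\in S\}$ with $|S|\ge3$ and $S\cap\bar S\neq\emptyset$.

\begin{prop}
\label{prop:shapes}
The graph $\Gamma$ has one of the Shapes I--V or IV$'$.
\end{prop}
\begin{proof}
References (i)--(iii) are to Proposition~\ref{prop:graph}.

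Case 1: every edge is short. Let $\gamma=\beta+\eta$ be a neighbor of $\beta$. The reflection $r_\eta$ exchanges $\beta$ and $\gamma$, fixes their common neighbors, and adds $\eta$ to the other neighbors of $\beta$. By (i) and regularity, $r_\eta\Gamma[\beta]=\Gamma[\gamma]$.

Fix $\beta$, and let $\Psi$ be the root system generated by $\Gamma(\beta)-\beta$. Consider the elements $g\in W$ with $g\beta\in E$ and $g\Gamma[\beta]=\Gamma[g\beta]$. Since $gr_\eta=r_{g\eta}g$, they are closed under right multiplication by $r_\eta$ for $\eta\in\Gamma(\beta)-\beta$, so they include $W_\Psi$. By connectedness, $W_\Psi$ acts transitively on $\Gamma$.

Take $\beta$ to be the lowest element of $E$. It is not in the span of $\Psi$, for otherwise the sum of $E$ would vanish. So $\beta$ and the simple roots of $\Psi$ are linearly independent, with pairwise nonpositive inner products. They form a simple system, which is connected because each component of $\Psi$ contains an edge vector at $\beta$. The stabilizer of $\beta$ is transitive on the roots $\eta$ with $\ip\eta\beta=-1$ in each component. Hence two elements of $E$ are adjacent exactly when they differ by a root of $\Psi$.

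An irreducible subsystem of $\Phi$ is of type $A$ on a set of signed coordinates, or of type $D_r$ on $r\geq3$ coordinates. Since $\Gamma$ is not complete, in the first case $\beta$ is an interior node, and we get Shape I. In the second case we get Shape III if $\beta$ is a spin node, and Shape II otherwise.

Case 2: there is a long edge $\beta\beta'$, but no long edge lies in a cross-polytope with more than four vertices. Let $\Lambda$ be as in Lemma~\ref{lem:long}, and let $R=\Gamma[\beta]\cap\Gamma[\beta']$. Then $R$ is a clique, and no edge joins $\Lambda$ to $R\setminus\{\beta\}$. Indeed, a failure of either statement would put $\beta\beta'$ in a cross-polytope containing a triangle. By (i), $E$ contains the grid of distinct points
\[
\gamma+\delta-\beta,\qquad \gamma\in R,\quad \delta\in\Lambda\cup\{\beta\}.
\]

Let $\gamma,\gamma'\in R\setminus\{\beta\}$ be distinct, and let $\delta=\beta+\eta\in\Lambda$. We have $\gamma'\not\sim\gamma+\eta$, since otherwise (iii), applied to $\beta$ and $\gamma+\eta$, would give $\gamma'+\delta=\gamma+\delta$. Now (i) gives $\gamma'+\eta\sim\gamma+\eta$. So the translates of $R$ in the grid are cliques, and symmetrically so are those of $\Lambda\cup\{\beta\}$. Each grid point thus has $d-1$ neighbors in the grid, and by (ii) the grid is all of $\Gamma$.

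The roots in $\Lambda-\beta$ have pairwise inner product $1$. They do not form a triple $\{e_p+e_q,e_p+e_r,e_q+e_r\}$, because the integer vector $\beta$ pairs to $-1$ with each of them. So they have the form $e_i-e_{i_0}$ for a fixed $i_0$. This is Shape I, with $\Lambda\cup\{\beta\}$ as a column.

Case 3: some long edge lies in a cross-polytope $O$ with at least six vertices. Its antipodal pairs $\beta,\beta^*$ are at squared distance $6$, so their sum is a root $\kappa=e_a-e_b$. Thus $O=\{e_a-e_k,\ e_k-e_b\mid k\in S\}$ with $|S|\ge3$. If $E=O$, we have Shape IV or IV$'$.

Otherwise, let $\xi\notin O$ be adjacent to some $\beta\in O$. It is adjacent to at most one vertex of each antipodal pair. Any pair other than $\{\beta,\beta^*\}$ can be named $\gamma,\gamma^*$ with $\beta\gamma$ long. If $\xi\not\sim\gamma$, then $\xi\sim\gamma^*$ by Lemma~\ref{lem:long}. So $\xi$ is adjacent to exactly one vertex $\beta_1,\beta_2,\dots$ of each pair.

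Put $\tau=\ip\xi\kappa\ge-1$ and $t_i=\ip\xi{\beta_i}\in\{0,1\}$. For $i\ne j$, the relation $\xi-\beta_i\perp\beta_j^*-\beta_i$ reads
\[
t_i+t_j=\tau+1+\ip{\beta_i}{\beta_j}.
\]
Suppose $\tau=-1$. Then all $t_i=0$, since $\ip\xi{\beta_i^*}\ge-1$, and so the $\beta_i$ are pairwise orthogonal. Hence $\beta_2^*\perp\beta_3^*$, contradicting Lemma~\ref{lem:long} for the long edge $\beta_1\xi$. Suppose $\tau\ge1$. Then all $t_i=1$, and the $\beta_i$ are again pairwise orthogonal. The root $\xi+\beta_2^*-\beta_1$ pairs to $2$ with $\beta_3$, so it equals $\beta_3$. But it is not adjacent to $\beta_1$, by (i), a contradiction.

So $\tau=0$, and at most one $t_i$ vanishes. Replacing that $\beta_i$ by $\beta_i^*$, we obtain at least three roots, one from each pair, with pairwise inner product $1$. This forces $S\cap\bar S=\emptyset$, and these roots are either all the $e_a-e_k$ or all the $e_k-e_b$. The two possibilities are exchanged by the relabeling $(a,b,S)\mapsto(\bar b,\bar a,\bar S)$. Since $\xi$ has only two nonzero coordinates, up to this relabeling one of the following holds:
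\begin{itemize}
\item $\xi=e_a+e_b$, and $\xi$ is adjacent to every $e_a-e_k$;
\item $S=\{k,l,m\}$ and $\xi=e_k+e_l$, and $\xi$ is adjacent to $e_k-e_b$, $e_l-e_b$, and $e_a-e_m$.
\end{itemize}
The relabeling replaces these roots $\xi$ by their negatives, and we may assume that one of the listed roots occurs.

By (i), $e_k+e_l$ produces the neighbor $e_a+e_b$ of $O$, and $e_a+e_b$ produces every $e_k+e_l$. So $|S|=3$, all four listed roots lie in $E$, and their negatives do not. By (i) again, these four are pairwise adjacent. The vertices of $O$ thus have degree six, and each of our ten vertices has six neighbors among the ten. By (ii) they form all of $\Gamma$. This is Shape V, with $A=S\cup\{\bar b\}$.
\end{proof}

\subsection{Equations for the slice}
The set $E$ has a level function $\lambda$. This is Lemma~\ref{lem:level} for Shapes I--V, and in Shape IV$'$ we may take $\lambda=\ip{e_a-e_b}{\cdot}$.

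\begin{lemma}
\label{lem:quadrics}
Let $\beta\in E$.
\begin{itemize}
\item[(a)] The ring $\C[N][x_\beta^{-1}]$ is a polynomial ring over $\C[x_\beta^{\pm1}]$ in the $x_\delta$ for $\delta\in\Gamma(\beta)$.
\item[(b)] If $\e$ is at distance two from $\beta$, then on $N$ the product $x_\beta x_\e$ equals a quadratic form in these $x_\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The functional $2\lambda-\ip\beta\cdot$ vanishes on $\beta$ and is positive on the rest of $E$. By \eqref{eq:cone}, it grades the ring nonnegatively, with $\C[x_\beta^{\pm1}]$ in degree zero. The positive part $J$ is the ideal of $\n_\beta\setminus\{0\}$. The $x_\delta$ generate $J/J^2$ by Proposition~\ref{prop:graph}(v), so they generate the ring over $\C[x_\beta^{\pm1}]$. They are algebraically independent because $\dim N=d$.

(b) By (a) and homogeneity for $\lambda$, the function $x_\e/x_\beta$ is a combination of monomials $\prod_{i=1}^m(x_{\delta_i}/x_\beta)$ in which the vectors $\eta_i=\delta_i-\beta$ sum to $\e-\beta$. Whenever $\beta+\eta$ is a root we have $|\eta|^2=-2\ip\eta\beta$. Hence $|\sum\eta_i|^2=\sum|\eta_i|^2$, and by \eqref{eq:acute} the $\eta_i$ are pairwise orthogonal. As $|\e-\beta|^2\le6$, we have $m\in\{2,3\}$.

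Choose a square $\beta,\gamma,\e,\gamma'$ with $\eta=\gamma-\beta$ short. If $\delta_i\notin\Gamma[\gamma']$, then $\eta_i\perp\gamma'-\beta$, so $\ip{\eta_i}\eta=\ip{\eta_i}{\e-\beta}=|\eta_i|^2$. Since $|\eta|\le|\eta_i|$, this forces $\delta_i=\gamma$. If $\delta_i=\gamma'$, then the other $\eta_j$ sum to $\eta$, so $m=2$. Therefore
\[
x_\beta^2x_\e=x_\gamma\,(t\,x_\beta x_{\gamma'}+q_1)+x_\beta q_2+f,
\]
where $t\in\C$, and the quadratic forms $q_1,q_2$ and the cubic form $f$ involve only common neighbors of $\beta$ and $\gamma'$.

Read this identity in $\C[N][x_{\gamma'}^{-1}]$. By (a), the elements $x_\beta$, $x_\e$, and the variables in $q_1,q_2,f$ are among its free generators. Comparing coefficients of $x_\e$ shows that $t\,x_\beta x_{\gamma'}+q_1$ divides $x_\beta^2$, so $q_1=0$. Then $x_\beta$ divides $f$, so $f=0$.
\end{proof}

\begin{prop}
\label{prop:is-frame}
The graph $\Gamma$ is the graph of a frame for $y$.
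\end{prop}
\begin{proof}
By Propositions~\ref{prop:graph}(v),(vi) and~\ref{prop:shapes}, we need only exclude Shape IV$'$. For $k\in S$, let $\bx_k$ and $\bx_k'$ be the components of a point of $N$ along $\n_{e_a-e_k}$ and $\n_{e_k-e_b}$. Put $t_k=[\bx_k,\bx_k']\in\mathfrak g_{e_b-e_a}\cong\C$. Lemma~\ref{lem:quadrics}(b) gives a nontrivial relation $\sum_k c_kt_k=0$ on $N$.

Any two antipodal pairs form a square, and Lemma~\ref{lem:rank3}(b) gives the equation of its cone. For $l\ne\pm k$ the equation is
\[
[\bx_k+\bx_l,\ \bx'_k+\bx'_l]=t_k+t_l=0,
\]
so $c_k=c_l$. For $l=\bar k$, a short side joins $e_a-e_k$ to $e_{\bar k}-e_b$, and the equation is
\[
[\bx_k+\bx'_{\bar k},\ \bx'_k+\bx_{\bar k}]=t_k-t_{\bar k}=0,
\]
so $c_k=-c_{\bar k}$. Since $|S|\ge3$ and $S\cap\bar S\ne\emptyset$, all $c_k$ vanish, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:unique}
Let $N'\subset\n_E$ be an isolated slice at $y$ with the same graph as $N$. Then $N=N'$.
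\end{lemma}
\begin{proof}
For $\dim V\le3$, the components of $N_V$ are determined by $y$ and $\Gamma$. For singular components this is Lemma~\ref{lem:rank3}. The coordinate ring of a smooth component $Y$ is generated by the $x_\beta$ with $\beta\in E(Y)$. These roots have pairwise nonnegative inner products, so no sum of two or more of them is a root. Hence $Y=\n_{E(Y)}$.

The coefficient of $x_\delta x_{\delta'}$ in Lemma~\ref{lem:quadrics}(b) is found by restricting to the component of $N_{\spn(\beta,\delta,\delta')}$ through $\n_\beta$. So the same relations hold on $N$ and $N'$. Fix $\beta$. By induction on the distance from $\beta$, each $x_\e$ with $\e\in E$ is the same rational function of the $x_\delta$, $\delta\in\Gamma[\beta]$, on both slices. The projection $\n\to\n_E$ therefore induces a finite birational map $N\to N'$, which is an isomorphism because $N'$ is normal.

Say that a polynomial on $\n$ \emph{agrees} if its restrictions to $N$ and $N'$ correspond under this isomorphism. It suffices to show that every $x_\zeta$ agrees. This holds for $\zeta\in E$. It also holds if $\zeta$ is not in the monoid $\N E$, since then $x_\zeta$ vanishes on both slices.

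Let $\e\in E$. By Lemma~\ref{lem:fields}, $D_\e$ induces derivations of $\C[N]$ and $\C[N']$. For $\delta\in\Gamma[\e]$, the sum $\delta+\e$ is not a root, so $D_\e x_\delta$ has level two and no linear term. Each of its monomials thus either vanishes on both slices or is a product of two coordinates indexed by $E$. So the two derivations correspond on a transcendence basis, and hence everywhere.

Finally, let $\zeta\in\N E\setminus E$ be a root. Some summand $\e\in E$ of $\zeta$ has $\ip\zeta\e>0$, so $\xi=\zeta-\e\in\Asc(y)$. By induction on height $x_\xi$ agrees, and hence so does $D_\e x_\xi$. This is a nonzero multiple of $x_\zeta$ plus a polynomial in coordinates of smaller height, so $x_\zeta$ agrees.
\end{proof}

\section{From frames to components}
\label{sec:sufficiency}
Let $F$ be a frame for $y$, with $E,\Psi,K,L,c$ as in Definition~\ref{def:frame}, and let $V=\spn E$. Until the proof of Theorem~\ref{thm:main}, we work in $G_V$ and write $y$ for its pattern. We show that $\n_K$ is a slice, and then sweep it by $L$.

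\begin{lemma}
\label{lem:stable}
Each $W_\Psi$-orbit in $\Phi_V\setminus\Psi$ has constant sign with respect to $\Phi^+$, and also with respect to $y\Phi^+$. Consequently $L$ is a standard Levi subgroup of $G_V$, and it preserves $\n$.
\end{lemma}
\begin{proof}
The first claim is clear for singleton orbits and for orbits in $\pm\N E$. In Shapes II--V every orbit lies in $\pm\N E$.

In Shape I we use the cases of Lemma~\ref{lem:level}. If none holds, then $\Phi_V$ has type $A$, and each orbit is a singleton or lies in $\pm E$. In case (d), the remaining non-singleton orbits consist of the roots $\pm(e_i+e_k)$ with $k\in S$, and these lie in $\pm\N E$. The relabeling $(A,S,S')\mapsto(\bar A,\bar S',\bar S)$, available when $|A|=2$, turns (b) into (a) and preserves (c). In case (a), the roots $e_i+e_j$, and $e_i+e_k$ for $k\in S'$, lie in $\N E$. Up to sign and relabeling, two kinds of orbit remain:
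\begin{align*}
e_i+e_k&=(e_i-e_m)+(e_i+e_m)-(e_i-e_k), && m\in S\cap\bar S,\ \ k\in S\setminus\bar S;\\
-e_i-e_k&=(e_j-e_k)+(e_{\bar m}-e_i)-(e_j-e_m), && m\in S\cap\bar S',\ k\in S\setminus\bar S'.
\end{align*}
Such an orbit is disjoint from $E$. It consists of roots $\zeta=\beta+\gamma-\xi$, where $\beta,\gamma,\xi$ run through the entries of three fixed columns in a common row. The differences $\xi-\gamma=\beta-\zeta$ and $\xi-\beta=\gamma-\zeta$ are roots which do not depend on the row.

Suppose the orbit contains both a negative and a positive root. The negative one shows that these two differences are in $\Phi^+$. Being differences of labels, they are in $-y\Phi^+$. The positive one, $\zeta=\beta-(\xi-\gamma)$, is then in $\Asc(y)$. By (C) it is in $E$, a contradiction. The argument for $y\Phi^+$ is symmetric.

It follows that the reflection in a simple root of $\Psi$ makes only one positive root of $\Phi_V$ negative. So that root is simple in $\Phi_V$. Since $\Psi\cap\Asc(y)=\emptyset$, it also follows that $\Asc(y)$ is $W_\Psi$-stable.
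\end{proof}

\begin{lemma}
\label{lem:linear}
The subspace $\n_K$ is a slice.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fields}, we must show that $D_\zeta x_\xi$ vanishes on $\n_K$ whenever $\zeta,\xi\in\Asc(y)$ and $\xi\notin K$. In Shapes II--V, the set $K$ consists of pairwise orthogonal simple roots of $\Phi_V$. So $\zeta+\xi\notin\N K$, and the claim follows by weights.

In Shape I, the set $K$ is the row of some $i\in A$. Choose another $j\in A$. The functional $\ip{e_i-e_j}\cdot$ is at most $1$ on $\Asc(y)$, and on $E$ it equals $1$ exactly on $K$. So the restriction of $D_\zeta x_\xi$ to $\n_K$ has degree at most two. It has no linear term, by Lemma~\ref{lem:split}.

Consider a monomial $x_\beta x_\gamma$ with $\beta,\gamma\in K$ and $\beta+\gamma=\zeta+\xi$. Since $\xi\notin K$ and $\ip\beta\gamma\ge0$, comparing lengths gives $\beta\perp\gamma$ and $\ip\zeta\beta=\ip\zeta\gamma=1$. By Lemma~\ref{lem:split}, the roots $\beta-\zeta$ and $\gamma-\zeta$ are not in $\pm\Asc(y)$. So $y$ has pattern $2143$ in $\spn(\beta,\gamma,\zeta)$, and the coefficient of $x_\beta x_\gamma$ can be computed there. If $\{\beta,\gamma\}=\{13,24\}$, then (C) puts $\xi$ in $E$, hence in $K$, a contradiction. Otherwise $\{\beta,\gamma\}=\{23,14\}$. This plane is a slice by Lemma~\ref{lem:rank3}, so the coefficient vanishes.
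\end{proof}

The induction in the next lemma is the usual one for distinguished subexpressions; compare \cite{MR}.

\begin{lemma}
\label{lem:product}
Let $K=\{\gamma_1,\dots,\gamma_p\}\subset\Asc(y)$ be any set such that $\n_K$ is a slice $N_{y,z}$. Suppose that $\ip{\gamma_i}{\gamma_j}\ge0$ and $\gamma_j-\gamma_i\notin\Asc(y)$ for all $i,j$, and that $\gamma_j-\gamma_i\in\Phi^+$ only if $i<j$. Then $z=r_{\gamma_1}\cdots r_{\gamma_p}y$.
\end{lemma}
\begin{proof}
All orderings satisfying the hypothesis give the same product, since they order noncommuting reflections in the same way. We use induction on $|\Asc(y)|$, the empty case being trivial. Choose a simple root $\alpha\in\Asc(y)$, and let $s=r_\alpha$ and $K'=K\setminus\{\alpha\}$. We have $\Asc(sy)=s(\Asc(y)\setminus\{\alpha\})$. So $sK'$, in the induced order, satisfies the conditions on roots at $sy$.

If $\alpha\notin K$, then $sy\not\le z$, so $sz>z$ by the lifting property. Translating by $s$ gives $\n_{sK}\subset N_{sy,sz}$. Equality holds by dimension, and induction applies.

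If $\alpha\in K$, we may take $\gamma_1=\alpha$. As $\n_K$ is abelian, $X_z$ contains $BU_{-\alpha}\exp(\n_{K'})yB$, where $U_{-\alpha}$ is the root subgroup. The closure of $BU_{-\alpha}$ contains $s$, so $\n_{sK'}\subset N_{sy,z}$. Equality holds by dimension, and induction gives $z=s\,r_{\gamma_2}\cdots r_{\gamma_p}y$.
\end{proof}

\begin{prop}
\label{prop:sweep}
In the flag variety of $G_V$ we have $C_F=N_{y,\sigma_Fy}$.
\end{prop}
\begin{proof}
By the previous two lemmas, $\n_K=N_{y,z}$ with $z=r_{\gamma_1}\cdots r_{\gamma_p}y$. By Lemma~\ref{lem:stable}, we can write $B=U'B_L$, where $B_L=B\cap L$ and $L$ normalizes the unipotent group $U'$. The space $\n_K$ is spanned by highest weight vectors for $L$. Its stabilizer is the parabolic subgroup $H\supset B_L$ of $L$ whose Levi factor has roots $\Psi\cap K^\perp$. In each shape, $\ell(c)=\dim L/H=d_F-p$.

Since $\Psi\cap\Asc(y)=\emptyset$, the orbit $B_L\,yB$ is dense in $L\,yB$. Hence
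\[
X_z=\overline{U'\exp(\n_K)B_L\,yB}=\overline{U'\exp(\n_K)L\,yB},
\]
and this variety is $H$-stable. So $L\cdot X_z=\overline{BcX_z}$ is a Schubert variety $X_v$, where $v$ is the Demazure product of $c$ and $z$. Thus
\[
\ell(v)\le\ell(c)+\ell(z)=\ell(y)+d_F .
\]
For $g\in L$ and $\bx\in\n_K$, the variety $X_v$ contains $g\exp(\bx)g^{-1}yB$. So $C_F\subset N_{y,v}$. As $\dim C_F=d_F$, equality holds both here and in the bound on $\ell(v)$. In particular $v=cz=\sigma_Fy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be a frame for $y$. By Proposition~\ref{prop:sweep}, a dense subset of $C_F$ lies in the $(B\cap G_V)$-orbit of $\sigma_FyB$, and so in the Schubert cell of $\sigma_Fy$ in $G/B$. If $w=\sigma_Fy$ and $\ell(w)=\ell(y)+d_F$, then $C_F\subset N_{y,w}$ are irreducible of the same dimension, hence equal. So $N_{y,w}$ is isolated.

Conversely, suppose that $N=N_{y,w}$ is isolated. By Proposition~\ref{prop:is-frame}, its graph is that of a frame $F$. By \eqref{eq:cone}, $N$ lies in $\n_V$ for $V=\spn E$, so it is an isolated slice for $G_V$. By Proposition~\ref{prop:sweep}, so is $C_F$, and it has the same graph. Lemma~\ref{lem:unique} gives $N=C_F$. Comparing dense Schubert cells gives $w=\sigma_Fy$, and comparing dimensions gives $\ell(w)=\ell(y)+d_F$.
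\end{proof}

\begin{ex}
\label{ex:D4}
Here are three frames of Shape I in $\D_4$. In each, $\ell(\sigma_Fy)=\ell(y)+4$, and the slice is the cone over $\PP^1\times\PP^2$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$y$ & $A$ & $S$ & $S'$ & $\sigma_Fy$\\ \hline
$[1,3,2,4]$ & $\{2,3\}$ & $\{\bar1,1\}$ & $\{4\}$ & $[\bar1,4,\bar3,2]$\\
$[\bar1,\bar2,4,3]$ & $\{3,4\}$ & $\{\bar2,1,2\}$ & $\emptyset$ & $[\bar2,1,3,\bar4]$\\
$[\bar1,\bar4,3,2]$ & $\{2,3\}$ & $\{\bar4,\bar1,1\}$ & $\emptyset$ & $[1,\bar3,2,\bar4]$\\ \hline
\end{tabular}
\end{center}
The first accounts for the singular $D_4$ pattern of Billey and Postnikov \cite{BP}. In the third, $E$ spans the root system, yet $y$ is not the longest element of a parabolic subgroup. This never happens for the intervals in Theorem~\ref{thm:type-A}.
\end{ex}

\begin{remark}
The element $\sigma_F$ depends only on the configuration of roots, and not on $y$. To find the components for a given $w$, one therefore sets $y=\sigma_F^{-1}w$ for each configuration of positive roots, and keeps $y$ if the configuration is a frame for $y$ and the lengths differ by $d_F$.
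\end{remark}

\begin{thebibliography}{99}

\bibitem{Billey} S.~Billey, \emph{Pattern avoidance and rational smoothness of Schubert varieties}, Adv. Math. \textbf{139} (1998).

\bibitem{BB} S.~Billey and T.~Braden, \emph{Lower bounds for Kazhdan--Lusztig polynomials from patterns}, Transform. Groups \textbf{8} (2003).

\bibitem{BL} S.~Billey and V.~Lakshmibai, \emph{Singular loci of Schubert varieties}, Progr. Math. 182, Birkh\"auser, 2000.

\bibitem{BP} S.~Billey and A.~Postnikov, \emph{Smoothness of Schubert varieties via patterns in root subsystems}, Adv. in Appl. Math. \textbf{34} (2005).

\bibitem{BW} S.~Billey and G.~Warrington, \emph{Maximal singular loci of Schubert varieties in $SL(n)/B$}, Trans. Amer. Math. Soc. \textbf{355} (2003).

\bibitem{BrionPolo} M.~Brion and P.~Polo, \emph{Generic singularities of certain Schubert varieties}, Math. Z. \textbf{231} (1999).

\bibitem{Carrell} J.~Carrell, \emph{The Bruhat graph of a Coxeter group, a conjecture of Deodhar, and rational smoothness of Schubert varieties}, Proc. Sympos. Pure Math. \textbf{56} (1994).

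\bibitem{CK03} J.~Carrell and J.~Kuttler, \emph{Smooth points of $T$-stable varieties in $G/B$ and the Peterson map}, Invent. Math. \textbf{151} (2003).

\bibitem{CK06} J.~Carrell and J.~Kuttler, \emph{Singularities of Schubert varieties, tangent cones and Bruhat graphs}, Amer. J. Math. \textbf{128} (2006).

\bibitem{Cortez} A.~Cortez, \emph{Singularit\'es g\'en\'eriques et quasi-r\'esolutions des vari\'et\'es de Schubert pour le groupe lin\'eaire}, Adv. Math. \textbf{178} (2003).

\bibitem{Dou} M.~Dou, \emph{The Woo--Yong conjecture}, arXiv:2611.09237.

\bibitem{GG} C.~Gaetz and Y.~Gao, \emph{On the minimal power of $q$ in a Kazhdan--Lusztig polynomial}, Adv. Math. \textbf{457} (2024), 109941.

\bibitem{KLR} C.~Kassel, A.~Lascoux, and C.~Reutenauer, \emph{The singular locus of a Schubert variety}, J. Algebra \textbf{269} (2003).

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Representations of Coxeter groups and Hecke algebras}, Invent. Math. \textbf{53} (1979).

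\bibitem{Kumar} S.~Kumar, \emph{The nil Hecke ring and singularity of Schubert varieties}, Invent. Math. \textbf{123} (1996).

\bibitem{LS} V.~Lakshmibai and B.~Sandhya, \emph{Criterion for smoothness of Schubert varieties in $Sl(n)/B$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{100} (1990).

\bibitem{Manivel} L.~Manivel, \emph{Le lieu singulier des vari\'et\'es de Schubert}, Internat. Math. Res. Notices (2001), no.~16.

\bibitem{MR} R.~Marsh and K.~Rietsch, \emph{Parametrizations of flag varieties}, Represent. Theory \textbf{8} (2004).

\bibitem{Maurer} S.~Maurer, \emph{Matroid basis graphs I}, J. Combin. Theory Ser. B \textbf{14} (1973).

\bibitem{Robles} C.~Robles, \emph{Singular loci of cominuscule Schubert varieties}, J. Pure Appl. Algebra \textbf{218} (2014).

\bibitem{Woo09} A.~Woo, \emph{Permutations with Kazhdan--Lusztig polynomial $P_{id,w}(q)=1+q^h$}, with an appendix by S.~Billey and J.~Weed, Electron. J. Combin. \textbf{16} (2009).

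\bibitem{Woo10} A.~Woo, \emph{Interval pattern avoidance for arbitrary root systems}, Canad. Math. Bull. \textbf{53} (2010).

\bibitem{WY08} A.~Woo and A.~Yong, \emph{Governing singularities of Schubert varieties}, J. Algebra \textbf{320} (2008).

\bibitem{WY23} A.~Woo and A.~Yong, \emph{Schubert geometry and combinatorics}, arXiv:2303.01436.

\end{thebibliography}
\end{document}
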